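\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\overline\Gamma}

\title{\bf Hessian estimates for the Lagrangian mean curvature equation with Osgood phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove interior $C^{1,1}$ estimates for the Lagrangian mean curvature equation when the phase is log-Lipschitz or, more generally, satisfies an Osgood condition. They hold for all $(n-1)$-convex $C^0$ viscosity solutions. This class contains the convex solutions and the solutions with critical and supercritical phase. For moduli of continuity with $\omega(t)/t^\gamma$ nondecreasing for some $\gamma>0$, the estimates hold if and only if $\int_0dt/\omega(t)=\infty$. As an application we obtain interior $C^{2,\alpha}$ regularity, which for convex viscosity solutions is new already when the phase is Lipschitz.
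\end{abstract}

\section{Introduction}

We consider, in dimensions $n\ge2$, the Lagrangian mean curvature equation
\begin{equation}\label{eq}
F(D^2u):=\arctan\lambda_1+\dots+\arctan\lambda_n=\phi(x),
\end{equation}
where $\lambda_1\ge\dots\ge\lambda_n$ are the eigenvalues of $D^2u$. The graph $(x,Du)$ is a Lagrangian submanifold with mean curvature $J\nabla_g\phi$, and a constant phase $\phi$ gives the special Lagrangian equation (Harvey--Lawson \cite{HL}). The phase $(n-2)\frac\pi2$ is called critical and larger phases supercritical (Yuan \cite{Y}). Negative phases are handled by passing to $-u$.

The best interior Hessian estimates known for \eqref{eq} require a Lipschitz phase. Zhou \cite{Z} proved them for smooth convex solutions and for $\phi\ge(n-2)\frac\pi2+\theta$ with $\theta>0$. Ding \cite{D2} reached $\phi\ge(n-2)\frac\pi2$, with a bound depending on $\sup|Du|$. For $n\ge3$, Chen--Zhou--Zhu \cite{CZZ} then proved the matching gradient estimate and the regularity of viscosity solutions in that range. Since there are singular solutions with H\"older phase (Bhattacharya \cite{B}), Lipschitz continuity has been regarded as the sharp assumption. We show that the threshold is Osgood's condition instead.

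By a \emph{modulus} we mean a continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. The phase \emph{has modulus} $\omega$ if $|\phi(x)-\phi(y)|\le\omega(|x-y|)$. Our assumption is
\begin{equation}\label{osgood}
\omega^*(t):=\int_0^t\frac{\omega(s)}s\,ds<\infty\qquad\text{and}\qquad\int_0^1\frac{dt}{\omega^*(t)}=\infty .
\end{equation}
Concavity gives $\omega\le\omega^*$. Call $\omega$ \emph{regular} if $\omega^*\le C\omega$ near $0$. This holds whenever $\omega(t)/t^\gamma$ is nondecreasing near $0$ for some $\gamma>0$. For a regular modulus, \eqref{osgood} is exactly Osgood's condition $\int_0^1dt/\omega(t)=\infty$.

Let $\Gamma$ be the cone of symmetric matrices whose elementary symmetric functions $\sigma_1,\dots,\sigma_{n-1}$ are positive. Its closure is $\G=\{\sigma_1,\dots,\sigma_{n-1}\ge0\}$. A continuous function $u$ is \emph{$(n-1)$-convex} if $D^2\psi(x)\in\G$ whenever a $C^2$ function $\psi$ touches $u$ from above at $x$. Convex functions are $(n-1)$-convex. So is every viscosity solution of \eqref{eq} with $\phi\ge(n-2)\frac\pi2$, because $F(X)\ge(n-2)\frac\pi2$ implies $X\in\G$ (Wang--Yuan \cite[Lemma 2.1]{WY14}).

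\begin{theorem}[Osgood phase]\label{main}
Let $u$ be a bounded $(n-1)$-convex $C^0$ viscosity solution of \eqref{eq} in $B_4$. Suppose that $\phi$ has a modulus $\omega$ satisfying \eqref{osgood}. Then $u\in C^{1,1}(B_1)$ and
\[
\|D^2u\|_{L^\infty(B_1)}\le C(n,\omega,\osc_{B_4}u).
\]
In particular this holds if $u$ is convex, or if $\phi\ge(n-2)\frac\pi2$.

If $\phi$ is $\Lambda$-Lipschitz and $u$ is $K$-Lipschitz in $B_3$ with $K\ge1$, then
\begin{equation}\label{explicit}
\|D^2u\|_{L^\infty(B_1)}\le4\exp\big(120K(\Lambda+2nK)\big).
\end{equation}
\end{theorem}

\begin{theorem}[Sharpness]\label{sharp}
Let $\omega$ be a modulus with $\int_0^1dt/\omega(t)<\infty$, and let $c<n\frac\pi2$. There are smooth convex solutions $u_j$ of \eqref{eq} in $B_4$, bounded in $C^1$, whose phases $\phi_j\ge c$ have modulus $\omega$, such that $|D^2u_j(0)|\to\infty$. They converge to a convex viscosity solution which is not $C^{1,1}$ near $0$.
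\end{theorem}

Thus, for a regular modulus, the Hessian estimate holds if and only if Osgood's condition does. For instance, if $\omega(t)=t\log^p(1/t)$ near $0$ with $p\ge0$, it holds exactly when $p\le1$.

The gradient bound that enters Theorem \ref{main} needs much less.

\begin{theorem}[Gradient estimate for continuous phase]\label{grad}
Let $u$ be a bounded $(n-1)$-convex $C^0$ viscosity solution of \eqref{eq} in $B_4$, with $\phi$ continuous. Let $0<r\le\frac12$ be such that $|\phi(x)-\phi(y)|\le1$ whenever $|x-y|\le r$. Then $u$ is Lipschitz in $B_3$ with constant
\[
\frac{32}{r}\osc_{B_4}u+4(n+1)r .
\]
\end{theorem}

\begin{theorem}[Interior regularity]\label{reg}
In Theorem \ref{main}, suppose also that $\phi\in C^{0,\alpha}(B_4)$ for some $\alpha\in(0,1)$. Then $u\in C^{2,\alpha}(B_{1/2})$ and
\[
\|D^2u\|_{C^{0,\alpha}(B_{1/2})}\le C(n,\alpha,\omega,\osc_{B_4}u,[\phi]_{C^{0,\alpha}(B_4)}).
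\]
For a Lipschitz or log-Lipschitz phase this applies with every $\alpha\in(0,1)$.
\end{theorem}

For constant phase, Hessian estimates were proved by Warren--Yuan \cite{WaY} in dimension two, by Chen--Warren--Yuan \cite{CWY} for convex solutions, and by Wang--Yuan \cite{WY14} for critical and supercritical phases. Shankar \cite{S} gave a proof by doubling. Smooth solutions with constant phase under constraints somewhat weaker than $(n-1)$-convexity were treated by Zhou \cite{Z2} and Fung \cite{F}. At subcritical phases some constraint is needed, by the examples of Nadirashvili--Vl\u adu\c t \cite{NV} and Wang--Yuan \cite{WY13}. For $C^{1,1}$ or $C^2$ phases see Bhattacharya \cite{B}, Lu \cite{Lu} and Bhattacharya--Mooney--Shankar \cite{BMS}. Convex viscosity solutions are regular for constant phase by Chen--Shankar--Yuan \cite{CSY}, and for twice differentiable phases by Bhattacharya--Shankar \cite{BS1,BS2}. The case of a Lipschitz phase was left open in \cite{Z}, and Theorem \ref{reg} settles it.

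The bound in \cite{WY14} is $C\exp(CK^{2n-2})$, or $C\exp(CK^{2n-4})$ at the critical phase. Estimate \eqref{explicit} replaces the power by $2$ in all dimensions. We do not claim that this power is optimal: for constant phase it can be taken to be $1$ when $n=2$ \cite{WaY}, or under further constraints on the Hessian \cite{D1}. We also do not treat sign-changing phases in dimension two. For moduli that are not regular, a gap remains between Theorems \ref{main} and \ref{sharp}.

One earlier statement needs a comment. In the introduction of \cite{D2}, for any function $f$ with $f(t)\to\infty$ as $t\to0$, smooth solutions are described with $|D\phi_\eps(x)|\le f(|x|+\eps)$ and $|D^2u_\eps(0)|\to\infty$. The statement there includes no bound on $u_\eps$. By Theorem \ref{main}, such a family cannot have bounded oscillation when, say, $f(t)=\log(4/t)$.

We now describe the proof. The equation is never differentiated. For three collinear points we compare the jump between the two chord slopes of $u$ with $\kappa(d)$, where $d$ is the total length and $1/\kappa'$ is essentially a small constant plus $\omega^*$. Condition \eqref{osgood} lets $\kappa$ exceed every possible jump while $\kappa'(0)$ stays finite. At a point where the comparison fails, we move the two outer points along the line. This shows that the middle Hessian dominates an average of rank-one enlargements of the outer ones. Lemma \ref{rank} shows that each enlargement raises the phase by more than $\phi$ can vary between the points. That lemma takes the place of the Jacobi inequality, and it needs no semiconvexity.

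Two- and three-point maximum principles for Lipschitz and semiconcavity bounds go back to Ishii--Lions \cite{IL}. The closest work in method is that of Hung--Liu--Trudinger \cite{HLT}. They use a three-point maximum principle to obtain interior second derivative estimates without differentiating the equation, in particular for the quadratic Hessian equation. We claim no novelty for the principle itself; what adapts it to \eqref{eq} is the barrier $\kappa$ and Lemma \ref{rank}. A two-point function was used by Li--Wei \cite{LW} for gradient estimates at constant subcritical phase in dimension three.

\begin{notation}
$B_r$ is the open ball of radius $r$ about $0$. For a symmetric matrix $X$ we write $X[\xi]=\xi\cdot X\xi$, and $|X|$ is the operator norm. When $X$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, we put $g_j=1/(1+\lambda_j^2)$.
\end{notation}

\section{Interior Hessian estimates with Osgood phase}

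We begin with the algebra. The cone $\Gamma$ is open and convex, $\G+tI\subset\Gamma$ for $t>0$, and $\G$ is preserved by adding nonnegative matrices \cite{CNS}. Deleting one entry from a vector with $\sigma_1,\dots,\sigma_k>0$ leaves a vector with $\sigma_1,\dots,\sigma_{k-1}>0$ (see \cite{LT}). Deleting $n-2$ entries, we get
\begin{equation}\label{pair}
\lambda_j+\lambda_l\ge0\quad(j\ne l)\qquad\text{for }X\in\G,
\end{equation}
with strict inequality for $X\in\Gamma$. The function $F(X)$ is a continuous branch of $\arg\det(I+iX)$. The first lemma is Yuan's convexity computation \cite[Lemma 2.1]{Y}, carried out on $\Gamma$.

\begin{lemma}\label{quasi}
If $X,Y\in\G$ and $0\le t\le1$, then $F(tX+(1-t)Y)\ge\min\{F(X),F(Y)\}$.
\end{lemma}

\begin{proof}
By continuity we may take $X\ne Y$ in $\Gamma$. It suffices to show that $F$ has negative second derivative at each of its critical points on the segment. Let $Z\in\Gamma$ be such a point, taken diagonal with eigenvalues $\lambda_j$. Let $W=X-Y$ and $h_j=g_jW_{jj}$. Differentiating $\operatorname{Im}\log\det(I+i(Z+sW))$ at $s=0$, we find that the first derivative is $\sum h_j=0$. The second derivative is
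\[
-2\sum_j\lambda_jh_j^2-\sum_{j\ne l}(\lambda_j+\lambda_l)g_jg_lW_{jl}^2 .
\]
By the strict form of \eqref{pair}, it remains to prove that $\sum\lambda_jh_j^2>0$ when $h\ne0$. Note that $\lambda_{n-1}>0$ and $(h_1,\dots,h_{n-1})\neq0$. So this is clear if $\lambda_n\ge0$. If $\lambda_n<0$, then $\sigma_n<0$, and $\sigma_{n-1}=\sigma_n\sum\lambda_j^{-1}>0$ gives $\sum_{j<n}\lambda_j^{-1}<|\lambda_n|^{-1}$. Hence
\[
|\lambda_n|h_n^2\le|\lambda_n|\sum_{j<n}\lambda_j^{-1}\sum_{j<n}\lambda_jh_j^2<\sum_{j<n}\lambda_jh_j^2 .\qedhere
\]
\end{proof}

\begin{lemma}[Gain of phase]\label{rank}
Let $X\in\G$, $|e|=1$ and $X[e]\le\beta<m$. Put
\[
z=me-Xe,\qquad Y=X+\frac{z\otimes z}{m-X[e]} .
\]
Then $Y\in\G$ and $F(Y)-F(X)\ge\arctan m-\arctan\beta$.
\end{lemma}

\begin{proof}
Since $Y\ge X$, we have $Y\in\G$. Take $X$ diagonal, so that $z_j=(m-\lambda_j)e_j$. Then
\[
\frac{\det\big(I+i(X+\tau z\otimes z)\big)}{\det(I+iX)}=1+\tau\sum_jg_jz_j^2(\lambda_j+i).
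\]
As $z\ne0$, the right side lies in the open upper half-plane for all $\tau>0$. Hence $\gamma=F(Y)-F(X)$ lies in $(0,\pi)$. Using $m-X[e]=\sum e_j^2(m-\lambda_j)$, we get
\[
\cot\gamma=\frac{m-X[e]+\sum g_jz_j^2\lambda_j}{\sum g_jz_j^2}
=\frac{\sum e_j^2g_j(m-\lambda_j)(1+m\lambda_j)}{\sum e_j^2g_j(m-\lambda_j)^2}.
\]
Introduce the probability weights $w_j=e_j^2g_j/\sum_le_l^2g_l$. Since $1+m\lambda_j=1+m^2-m(m-\lambda_j)$,
\begin{equation}\label{cot}
\cot\gamma=(1+m^2)\frac{\sum w_j(m-\lambda_j)}{\sum w_j(m-\lambda_j)^2}-m .
\end{equation}
By \eqref{pair},
\[
(\lambda_j-\lambda_l)(g_j-g_l)=-(\lambda_j-\lambda_l)^2(\lambda_j+\lambda_l)g_jg_l\le0 .
\]
Multiplying by $e_j^2e_l^2$ and summing gives $\sum w_j\lambda_j\le\sum e_j^2\lambda_j\le\beta$. So $\sum w_j(m-\lambda_j)\ge m-\beta>0$. By the Cauchy--Schwarz inequality, the fraction in \eqref{cot} is then at most $1/(m-\beta)$. Therefore
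\[
\cot\gamma\le\frac{1+m\beta}{m-\beta}=\cot(\arctan m-\arctan\beta).\qedhere
\]
\end{proof}

\subsection{The gradient estimate: proof of Theorem \ref{grad}}

\begin{proof}
Fix a point of $B_3$ and translate it to the origin. Put
\[
h=\osc u,\qquad a=32h/r^2+4(n+1),\qquad\psi(t)=a(rt-t^2/2).
\]
We claim that
\[
u(x)-u(y)-\psi(|x-y|)-4h|x|^2\le0\qquad\text{for }|x|\le\tfrac12,\ |x-y|\le r .
\]
Taking $x=0$ then gives $u(0)-u(y)\le ar|y|$ for $|y|\le r$, which proves the theorem.

The claim holds if $|x|=\frac12$, if $|x-y|=r$, or if $x=y$. Suppose that there is a positive maximum. It is then attained at an interior point with $x\ne y$; put $e=(x-y)/|x-y|$. The Crandall--Ishii lemma \cite[Theorem 3.2]{CIL} gives matrices $X$ in the closed superjet of $u$ at $x$ and $Y$ in the closed subjet at $y$. They satisfy $X\in\G$, $F(X)\ge\phi(x)$, $F(Y)\le\phi(y)$ and, since $\psi''=-a$,
\begin{equation}\label{two}
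X[\xi]-Y[\eta]\le(8h+1)|\xi|^2+|\eta|^2-at^2\qquad\text{whenever }\xi=\eta+te .
\end{equation}
Note that $8h+1\le a/4$. With $\eta=0$, \eqref{two} gives $X[e]\le-3a/4$. Thus $\lambda_n(X)\le-3a/4\le-9$, and
\[
F(X)\le(n-1)\tfrac\pi2-1 .
\]
By \eqref{pair}, $X\ge3a/4$ on the hyperplane spanned by its first $n-1$ eigenvectors. This hyperplane does not contain $e$. So, given any $\eta$, we can choose $t$ such that $\xi=\eta+te$ lies in it. Then \eqref{two} yields
\[
Y[\eta]\ge\frac a2(|\xi|^2+t^2)-|\eta|^2\ge\Big(\frac a4-1\Big)|\eta|^2\ge n|\eta|^2 .
\]
Hence $F(Y)\ge n\arctan n\ge n\frac\pi2-1$. It follows that $\phi(y)-\phi(x)\ge\frac\pi2>1$, contrary to the choice of $r$.
\end{proof}

\subsection{The Hessian estimate: proof of Theorem \ref{main}}

\begin{proof}
By Theorem \ref{grad}, $u$ is $K$-Lipschitz in $B_3$ for some $K=K(n,\omega,\osc u)\ge1$. Put $A=2K$.

\medskip\noindent\textbf{Step 1.} We construct the barrier. Let
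\[
\tilde\omega(t)=\omega(t)+nAt,\qquad\Omega(t)=\omega^*(t)+nAt,\qquad\kappa(t)=\int_0^t\frac{ds}{\mu+60\,\Omega(s)} .
\]
Choose $d_1\in(0,\frac12]$ with $60\,\Omega(d_1)\le\frac12$. On $[0,1]$ we have $\omega^*(t)\ge\omega(t)\ge\omega(1)t$, so \eqref{osgood} gives $\int_0^{d_1}dt/\Omega=\infty$. We can therefore fix $\mu\in(0,\frac12]$, depending only on $n,\omega,K$, such that
\begin{equation}\label{big}
\kappa(d_1)\ge2K .
\end{equation}
On $(0,d_1]$ the function $\kappa$ is $C^2$ and concave, and $1\le\kappa'\le1/\mu$. The quantity $d/\kappa(d)$ is the harmonic mean of $\mu+60\,\Omega$ over $[0,d]$, so it is at most the arithmetic mean. Since $t\Omega'(t)=\tilde\omega(t)$ and $\tilde\omega$ is concave,
\begin{equation}\label{gap}
\frac1{\kappa'(d)}-\frac d{\kappa(d)}\ge60\Big(\Omega(d)-\frac1d\int_0^d\Omega\Big)=\frac{60}d\int_0^d\tilde\omega\ge30\,\tilde\omega(d).
\end{equation}

Fix a point of $B_1$ and translate it to the origin, so that $u$ is $K$-Lipschitz in $\overline B_2$. Consider configurations $P=(x,e,s_1,s_2)$ with
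\[
|x|\le1,\qquad|e|=1,\qquad s_1,s_2>0,\qquad d:=s_1+s_2\le d_1 .
\]
Write $x_0=x$, and $\nu_k=(-1)^ke$, $x_k=x+s_k\nu_k$ for $k=1,2$. We claim that
\begin{equation}\label{claim}
\Phi(P):=\frac{u(x_1)-u(x_0)}{s_1}+\frac{u(x_2)-u(x_0)}{s_2}-\kappa(d)-A|x|^2\le0 .
\end{equation}
In Steps 2--4 we suppose that $\Phi$ is positive somewhere and derive a contradiction.

\medskip\noindent\textbf{Step 2.} We regularize, so that a maximum exists and can be differentiated. For small $\eps>0$ let
\[
u^+(x)=\max_{y\in\overline B_2}\Big\{u(y)-\frac{|x-y|^2}{2\eps}\Big\}-K^2\eps,\qquad
u^-(x)=\min_{y\in\overline B_2}\Big\{u(y)+\frac{|x-y|^2}{2\eps}\Big\}+K^2\eps .
\]
The extremal points $y$ lie within $2K\eps$ of $x$. Moreover $u^+\le u-K^2\eps/2$, $u^-\ge u+K^2\eps/2$, and $u^\pm\to u$ as $\eps\to0$. Also $D^2u^+\ge-I/\eps$ and $D^2u^-\le I/\eps$. If $u^+$ is twice differentiable at $x\in B_{7/4}$, its Hessian belongs to the superjet of $u$ at an extremal point $y$. The same holds for $u^-$ and the subjet \cite[Lemma A.5]{CIL}. Put
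\[
q_k=\frac{u^+(x_k)-u^-(x_0)}{s_k}\le K-\frac{K^2\eps}{s_k},\qquad\Phi_\eps=q_1+q_2-\kappa(d)-A|x|^2 .
\]
Fix $\eps$ so small that $\Phi_\eps$ is positive somewhere. By \eqref{big} and $A=2K$, we have $\Phi_\eps<0$ if $d=d_1$, if $|x|=1$, or if some $s_k\le K\eps/2$. So $\Phi_\eps$ has a positive maximum at an interior configuration $\hat P$, and there $d>K\eps$.

Suppose that, at some configuration, $u^-$ is twice differentiable at $x_0$ and $u^+$ is twice differentiable at $x_1$ and $x_2$. Denote the gradients by $p_0,p_1,p_2$ and the Hessians by $X_0,X_1,X_2$. Put $v_k=(p_k-p_0)/s_k$. Then
\begin{equation}\label{first}
D_xq_k=v_k,\qquad\partial_{s_k}q_k=\frac{p_k\cdot\nu_k-q_k}{s_k},
\end{equation}
and the derivative of $q_1+q_2$ with respect to $e$, in a direction $\tau\perp e$, is $(p_2-p_1)\cdot\tau$. Differentiate $s_kq_k=u^+(x_k)-u^-(x_0)$ twice along the line $t\mapsto(x+t\zeta,e,s_1+tb_1,s_2+tb_2)$. This gives
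\begin{equation}\label{second}
s_k\ddot q_k=X_k[\zeta+b_k\nu_k]-X_0[\zeta]-2b_k\big(v_k\cdot\zeta+b_k\partial_{s_k}q_k\big).
\end{equation}

By Alexandrov's and Fubini's theorems, almost every configuration has this differentiability. Using a chart for $e$, the function $\Phi_\eps$ is semiconvex near $\hat P$. Apply Jensen's lemma \cite[Lemma A.3]{CIL} to $\Phi_\eps-|P-\hat P|^4$. We obtain such configurations $P^j\to\hat P$ with $D\Phi_\eps(P^j)\to0$ and $D^2\Phi_\eps(P^j)\le o(1)I$. The gradients $p_0,p_1,p_2$ are bounded along this sequence. So are the Hessians, because $X_1,X_2\ge-I/\eps$ and $X_0\le I/\eps$, while \eqref{second} with $b_1=b_2=0$ gives $\sum_k(X_k-X_0)/s_k\le(2A+o(1))I$.

Pass to a convergent subsequence. From now on all symbols refer to the limits at $\hat P$, with the derivatives of $q_k$ defined by \eqref{first} and \eqref{second}. Since $\kappa''\le0$, we have
\begin{gather}
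\partial_{s_k}q_k=\kappa'(d),\qquad v_1+v_2=2Ax,\qquad p_2-p_1\parallel e,\label{crit}\\
\ddot q_1+\ddot q_2\le2A|\zeta|^2\qquad\text{for all }\zeta,b_1,b_2 .\label{max}
\end{gather}
Moreover, there are points $y_k$ within $2K\eps$ of $x_k$ such that $F(X_0)\le\phi(y_0)$ and $F(X_k)\ge\phi(y_k)$ for $k=1,2$. As $|y_k-y_0|\le d+4K\eps\le5d$,
\begin{equation}\label{phase}
X_k\in\G,\qquad F(X_0)\le F(X_k)+5\omega(d)\qquad(k=1,2).
\end{equation}

\medskip\noindent\textbf{Step 3.} We turn \eqref{max} into a matrix inequality. Put
\[
t_1=\frac{s_2}d,\qquad t_2=\frac{s_1}d,\qquad\beta=2\kappa'(d),\qquad m=\kappa'(d)+\frac{q_1+q_2}d .
\]
Since $\Phi_\eps(\hat P)>0$ and $\kappa(d)/d\ge\kappa'(d)$,
\begin{equation}\label{m}
m>\kappa'(d)+\frac{\kappa(d)}d,\qquad m-\beta>\frac{A|x|^2}d .
\end{equation}
By \eqref{first} and \eqref{crit}, $p_k\cdot\nu_k=q_k+s_k\kappa'(d)$. Adding these two identities gives $(p_2-p_1)\cdot e=dm$. Hence $s_2v_2-s_1v_1=p_2-p_1=dm\,e$. Together with $v_1+v_2=2Ax$, this yields
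\[
v_k=m\nu_k+2At_kx .
\]
Insert this into \eqref{second} and multiply \eqref{max} by $s_1s_2/d\le d/4$. For all $\zeta,b_1,b_2$ we get
\begin{equation}\label{form}
\sum_{k=1}^2t_k\Big\{X_k[\zeta+b_k\nu_k]-2mb_k\,\nu_k\cdot\zeta-4At_kb_k\,x\cdot\zeta-\beta b_k^2\Big\}\le X_0[\zeta]+\frac{Ad}2|\zeta|^2 .
\end{equation}
Taking $\zeta=0$ and one of the $b_k$ equal to zero shows that
\begin{equation}\label{beta}
X_k[e]\le\beta\qquad(k=1,2).
\end{equation}
By \eqref{m},
\[
|4At_kb_k\,x\cdot\zeta|\le(m-\beta)b_k^2+\frac{4A^2|x|^2}{m-\beta}|\zeta|^2\le(m-\beta)b_k^2+4Ad|\zeta|^2 .
\]
Put $z_k=me-X_ke$. Then \eqref{form} implies
\[
\sum_{k=1}^2t_k\Big\{X_k[\zeta]-2(-1)^kb_k\,z_k\cdot\zeta-\big(m-X_k[e]\big)b_k^2\Big\}\le X_0[\zeta]+5Ad|\zeta|^2 .
\]
Maximizing over $b_1$ and $b_2$, we arrive at
\begin{equation}\label{matrix}
t_1Y_1+t_2Y_2\le X_0+5Ad\,I,\qquad Y_k=X_k+\frac{z_k\otimes z_k}{m-X_k[e]} .
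\end{equation}

\medskip\noindent\textbf{Step 4.} We compare the phases. By \eqref{beta}, Lemma \ref{rank} applies to $X_1$ and $X_2$. Combining it with \eqref{matrix} and Lemma \ref{quasi},
\[
F(X_0)+5nAd\ge F(t_1Y_1+t_2Y_2)\ge\min_kF(Y_k)\ge\min_kF(X_k)+\arctan m-\arctan\beta .
\]
Hence, by \eqref{phase},
\[
\arctan m-\arctan\beta\le5\,\tilde\omega(d).
\]
On the other hand $m>\beta\ge2$, and \eqref{m} gives $\frac1m\le\frac14\big(\frac1{\kappa'(d)}+\frac d{\kappa(d)}\big)$. So, by \eqref{gap},
\[
\arctan m-\arctan\beta=\int_{1/m}^{1/\beta}\frac{dt}{1+t^2}\ge\frac45\Big(\frac1\beta-\frac1m\Big)\ge\frac15\Big(\frac1{\kappa'(d)}-\frac d{\kappa(d)}\Big)\ge6\,\tilde\omega(d).
\]
Since $\tilde\omega(d)>0$, this is a contradiction. The claim \eqref{claim} follows.

\medskip\noindent\textbf{Step 5.} We conclude. Take $x=0$ and $s_1=s_2=s$ in \eqref{claim}, and recall that the origin was an arbitrary point of $B_1$. In the original coordinates,
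\[
u(x+se)+u(x-se)-2u(x)\le s\kappa(2s)\le\frac{2s^2}\mu\qquad\text{for }x\in B_1,\ 0<s\le d_1/2 .
\]
Thus $D^2u\le MI$ in the sense of distributions, with $M=2/\mu$. Being $(n-1)$-convex, $u$ is subharmonic, so also $D^2u\ge-(n-1)MI$. Hence $u\in C^{1,1}(B_1)$. At almost every point $D^2u\in\G$, and \eqref{pair} then gives $|D^2u|\le M$.

For a $\Lambda$-Lipschitz phase we have $60\,\Omega(t)=\ell t$ with $\ell=60(\Lambda+2nK)$. Take $d_1=1/(2\ell)$ and $\mu=\frac12e^{-2K\ell}$. Then $\kappa(d_1)=\ell^{-1}\log(1+e^{2K\ell})\ge2K$, and $M=4e^{2K\ell}$. This is \eqref{explicit}.
\end{proof}

\section{Interior $C^{2,\alpha}$ regularity}

\subsection{Proof of Theorem \ref{reg}}

\begin{proof}
By Theorem \ref{main}, almost everywhere in $B_1$ we have $F(D^2u)=\phi$ and
\[
D^2u\in\mathcal D:=\{Z\in\G:|Z|\le M\}.
\]
We first rewrite the equation with a concave operator. Let
\[
G(X,x)=\inf_{Z\in\mathcal D}\Big\{\tr\big[(I+Z^2)^{-1}(X-Z)\big]+(1+9M^2)\big(F(Z)-\phi(x)\big)^+\Big\}.
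\]
This operator is concave and uniformly elliptic in $X$, and
\[
|G(X,x)-G(X,y)|\le(1+9M^2)|\phi(x)-\phi(y)| .
\]

We check that $G(X,x)=0$ if $X\in\mathcal D$ and $F(X)=\phi(x)$. The choice $Z=X$ gives $G\le0$. For the reverse inequality, differentiate Lemma \ref{quasi} at an endpoint to get
\begin{equation}\label{support}
\tr\big[(I+Z^2)^{-1}(X'-Z)\big]\ge0\qquad\text{if }X',Z\in\G,\ F(X')\ge F(Z).
\end{equation}
This handles every $Z\in\mathcal D$ with $F(Z)\le F(X)$. If $F(Z)>F(X)$, choose $t\in(0,2M]$ with $F(X+tI)=F(Z)$. Then $nt\le(1+9M^2)(F(Z)-F(X))$. By \eqref{support} with $X'=X+tI$, the trace in the definition of $G$ is at least $-nt$. So $G\ge0$.

Thus $G(D^2u,x)=0$ almost everywhere. Since $u\in C^{1,1}$, this also holds in the viscosity sense \cite{Lio}. The Evans--Krylov theorem and Caffarelli's perturbation theorem \cite[Theorems 6.6 and 8.1]{CC} give an interior $C^{2,\gamma}$ estimate for some $\gamma\in(0,\alpha]$, with $\gamma$ and the constant depending only on the stated data.

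To raise the exponent, fix an interior point $x_0$ and expand $F$ about $X_0=D^2u(x_0)$. We find
\[
\tr\big[(I+X_0^2)^{-1}D^2u(x)\big]=f(x),\qquad|f(x)-f(x_0)|\le C|x-x_0|^{\min\{\alpha,2\gamma\}} .
\]
The pointwise Schauder estimate for constant coefficients, applied at each $x_0$, gives an interior $C^{2,\min\{\alpha,2\gamma\}}$ estimate. Finitely many repetitions reach the exponent $\alpha$.
\end{proof}

\appendix
\section{Failure of the estimates without Osgood's condition}

The examples below extend the power-type singular solutions known for H\"older phases \cite{B,BS2}.

\begin{proof}[Proof of Theorem \ref{sharp}]
Since $\omega$ is subadditive, the function $t\mapsto\omega(|t|)$ has modulus $\omega$. Let $\psi_j$ be its convolution with a smooth, even, nonnegative mollifier supported in $[-1/j,1/j]$. Then $\psi_j$ is smooth and positive, it has modulus $\omega$, and
\[
\psi_j(t)\ge\tfrac12\omega(|t|),\qquad\psi_j(0)\le\omega(1/j).
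\]
Define $f_j$ by $f_j''=1/\psi_j$ and $f_j(0)=f_j'(0)=0$. For a constant $a\ge1$ put
\[
u_j(x)=a\Big(f_j(x_1)+\frac{x_2^2+\dots+x_n^2}2\Big).
\]
These functions are smooth and convex. They are bounded in $C^1(B_4)$, because $|f_j'|\le2\int_0^4dt/\omega<\infty$ on $[-4,4]$. Their phases are
\[
\phi_j(x)=\frac\pi2-\arctan\frac{\psi_j(x_1)}a+(n-1)\arctan a .
\]
They have modulus $\omega$, and $\phi_j\ge c$ in $B_4$ for all $j$ once $a$ is large. However, $\partial_{11}u_j(0)\ge a/\omega(1/j)\to\infty$.

The phases converge uniformly. By dominated convergence, $f_j\to f$ in $C^1[-4,4]$, where $f''(t)=1/\omega(|t|)$ for $t\ne0$. By stability, $\lim u_j$ is a convex viscosity solution whose phase has modulus $\omega$. Its Hessian is unbounded near $\{x_1=0\}$.
\end{proof}

\end{document}
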